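# Tracy–Widom universality for the maximal crossing and nesting of randomly ordered graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place the vertices of a graph with $m$ edges on a line in uniformly random order. When the graph is a perfect matching, exact formulas show that the maximal crossing and the maximal nesting have asymptotically independent GOE Tracy–Widom fluctuations. We prove that the same limit holds for every graph of maximum degree at most $m^{1/3-\delta}$. The graph enters only through the centering $\sqrt{2m}-w/m$, where $w$ is the number of two-edge paths, and the exponent $1/3$ cannot be increased in this statement. The main step is a quantitative comparison between two arbitrary graphs of degree up to $m^{1/2-\delta}$, whose proof uses no exact solvability.

## 1. Introduction

Let $G$ be a finite simple graph whose vertices are linearly ordered. Edges $\{i_1,j_1\},\dots,\{i_r,j_r\}$ form an *$r$-crossing* if $i_1<\dots<i_r<j_1<\dots<j_r$, and an *$r$-nesting* if $i_1<\dots<i_r<j_r<\dots<j_1$. Write $\mathrm{cr}(G)$ and $\mathrm{ne}(G)$ for the largest sizes of a crossing and of a nesting. The first is the largest number of pairwise crossing edges in the convex drawing of $G$. The second is the number of queues needed to lay out $G$ in the given order [15]. In this paper the graph is fixed and the order is uniformly random.

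If $G$ consists of $m$ disjoint edges, we obtain a uniform complete matching of $[2m]$. Chen, Deng, Du, Stanley and Yan [9] combined their symmetry theorem with results of Baik and Rains [4, 5] to show that each of
$$
\frac{\mathrm{cr}-\sqrt{2m}}{\sigma_m},\qquad \frac{\mathrm{ne}-\sqrt{2m}}{\sigma_m},\qquad\text{where } \sigma_m:=2^{-1}(2m)^{1/6},
$$
converges to the GOE Tracy–Widom distribution $F$ [23]. Baik and Jenkins [3] proved that the two variables are asymptotically independent, and computed correction terms for the Poissonized matching. Further terms for the nesting were studied by Bornemann [7].

These results rest on the Robinson–Schensted correspondence and on determinantal formulas, which are not available for a general graph. Even the symmetry between the two statistics is lost: $K_{2,3}$ has an order with no $2$-nesting, but none without a $2$-crossing. For general graphs there is a central limit theorem for the *number* of crossings [2]. For the extremal statistics, laws of large numbers are known in several random bipartite and symmetric models [18, 20], and Kiwi and Loebl [19] studied the distribution in random regular bipartite graphs by enumeration. In the related setting of conjugation-invariant permutations, Kammoun [17] proved Tracy–Widom limits when there are $o(n^{1/6})$ cycles, and Dubach [12] proved general laws of large numbers. Our object is the limiting distribution for an arbitrary sparse graph.

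### 1.1. Joint distribution

Let $e(G)$ be the number of edges, $d_v$ the degree of $v$, and $\Delta(G)$ the maximum degree. For $e(G)=m$, set
$$
w(G):=\sum_v\binom{d_v}{2},\qquad \mu(G):=\sqrt{2m}-\frac{w(G)}{m}.
$$
Thus $w(G)$ counts the paths with two edges.

**Theorem 1.1.** *Fix $\delta>0$. Let $G=G_m$ be any sequence of graphs with $e(G)=m$ and $\Delta(G)\le m^{1/3-\delta}$. For all $x,x'\in\mathbb R$,*
$$
\lim_{m\to\infty}\mathbb P\left\{\frac{\mathrm{cr}(G)-\mu(G)}{\sigma_m}\le x,\ \frac{\mathrm{ne}(G)-\mu(G)}{\sigma_m}\le x'\right\}=F(x)F(x').
$$
*For every $c>0$, the statement becomes false if the hypothesis is replaced by $\Delta(G)\le c\,m^{1/3}$.*

No assumption is made on short cycles, expansion or regularity. The theorem covers cycles, grids, hypercubes and disjoint unions of cliques. For a $d$-regular graph the centering is $\sqrt{2m}-d+1$. Within the range of the theorem, the centering $\sqrt{2m}$ of the matching remains correct exactly when $w(G)=o(m^{7/6})$.

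The independence comes from the following estimate.

**Theorem 1.2.** *Fix $\delta,\varepsilon>0$. If $e(G)=m$, $\Delta(G)\le m^{1/2-\delta}$ and $f,g$ are $1$-Lipschitz, then*
$$
\bigl|\operatorname{Cov}\bigl(f(\mathrm{cr}(G)),g(\mathrm{ne}(G))\bigr)\bigr|\le C_{\delta,\varepsilon}\,m^{\varepsilon}\Bigl(1+\frac{w(G)}m\Bigr).
$$

For matchings this agrees, up to the factor $m^\varepsilon$, with the covariance of order one found in the Poissonized model in [3]. The proof explains that order: a crossing and a nesting have at most one edge in common.

### 1.2. Marginal distribution

From now on $X$ denotes either $\mathrm{cr}$ or $\mathrm{ne}$. The marginal limits are deduced from a comparison between two arbitrary graphs.

**Theorem 1.3.** *Fix $\delta,\varepsilon>0$. Let $G,G'$ have between $m/2$ and $2m$ edges and maximum degree at most $D\le m^{1/2-\delta}$. For every $1$-Lipschitz $f$,*
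$$
\bigl|\mathbb Ef(X(G))-\mathbb Ef(X(G'))\bigr|\le C_{\delta,\varepsilon}\,m^\varepsilon\left(\frac{|e(G)-e(G')|}{\sqrt m}+\frac{|w(G)-w(G')|}{m}+\frac{D^2}{\sqrt m}\right).
$$

Indicators of sets of integers are $1$-Lipschitz on $\mathbb Z$. Hence, for small degrees, the unscaled laws themselves agree asymptotically.

**Corollary 1.1.** *If $G$ and $G'$ both have $m$ edges, $w(G)=w(G')$, and their degrees are at most $m^{1/4-\delta}$, then the total variation distance between $X(G)$ and $X(G')$ tends to zero as $m\to\infty$.*

For larger degrees we obtain a two-term expansion.

**Corollary 1.2.** *If $e(G)=m$ and $\Delta(G)\le m^{1/2-\delta}$, then for every $\varepsilon>0$,*
$$
X(G)=\sqrt{2m}-\frac{w(G)}m+O_{\mathbb P}\bigl(m^{1/6}+m^{\varepsilon-1/2}\Delta(G)^2\bigr).
$$

We do not determine whether the Tracy–Widom law persists for all graphs beyond degree $m^{1/3}$ with a finer centering.

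### 1.3. Adding one edge

Fix a $1$-Lipschitz function $f$ and put $\Phi(H):=\mathbb Ef(X(H))$. Let $M_i$ be the matching with $i$ edges and $\Lambda$ the path with two edges. Define
$$
B(H):=\Phi(H\sqcup\Lambda)-\Phi(H\sqcup M_2).
$$
The basic formula of the paper says that the effect of a new edge depends, up to a small error, only on the degrees of its endpoints.

**Proposition 1.1.** *Fix $\delta,\varepsilon>0$. Let $e(H)=m$ and $\Delta(H)\le D\le m^{1/2-\delta}$. If $u,v$ are distinct nonadjacent vertices, then*
$$
\Phi(H+uv)-\Phi(H\sqcup M_1)=(d_u+d_v)B(H)+O_{\delta,\varepsilon}\bigl(D^2m^{\varepsilon-3/2}\bigr).
$$

We use this in a Lindeberg replacement scheme, a method applied to last passage percolation in thin rectangles in [22]. The first term on the right is not negligible after $m$ replacements, and we never evaluate it. Instead we move the edges one at a time while keeping $w$ nearly constant, so that these terms cancel. This reduces every graph to an Erdős–Rényi graph, which is exactly solvable.

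The difficulty lies in the error term. One must show that three given edges all influence $X$ with probability at most $m^{-3/2+\varepsilon}$, in a graph about which almost nothing is known. We do this by a change of measure that plants small cliques.

### 1.4. Organization of paper

Section 2 fixes notation. Section 3 shows that nearly maximal crossings and nestings are evenly spread, and Section 4 bounds the set of edges that can influence $X$. Proposition 1.1, Theorem 1.3 and Theorem 1.2 are proved in Sections 5, 6 and 7. Theorem 1.1 and Corollary 1.2 are proved in Section 8. The asymptotics for the Erdős–Rényi graph, which are needed there, are derived in Section 9.

## 2. Cliques and active chords

Generate the order by giving the vertices independent uniform labels in $[0,1]$. Each edge becomes a *chord*, that is, an unordered pair of points of $[0,1]$. A *clique* is a set of pairwise crossing chords if $X=\mathrm{cr}$, and of pairwise nested chords if $X=\mathrm{ne}$. The edges of a clique are vertex-disjoint.

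We write $\operatorname{dist}$ for the distance on $\mathbb R/\mathbb Z$ if $X=\mathrm{cr}$, and for the usual distance if $X=\mathrm{ne}$. Two chords are *within distance $r$* if their endpoints can be paired off at distance at most $r$.

Let $\Pi$ be a labelled graph. A *$K$-clique* is a clique of $\Pi$ with at least $X(\Pi)-K$ chords. A chord is *compatible* with a clique if it can be added to form a larger clique. It is *$K$-active* for $\Pi$ if it is compatible with some $K$-clique. In particular, every chord of a $K$-clique is $(K+1)$-active.

**Lemma 2.1.** *Let $\Pi\subset\Pi'$ be labelled graphs, and suppose that some set of $r$ vertices meets every edge of $\Pi'\setminus\Pi$.*

1. *$0\le X(\Pi')-X(\Pi)\le r$.*
2. *A chord that is $K$-active for one of the two graphs is $(K+r)$-active for the other.*
3. *If an edge of $\Pi'\setminus\Pi$ belongs to a maximal-size clique of $\Pi'$, then it is $r$-active for $\Pi$.*

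*Proof.* A clique of $\Pi'$ loses at most $r$ edges when it is restricted to $\Pi$. All three statements follow. ∎

Until Section 8 we fix $\delta>0$, let $m$ be large, and let $1\le D\le m^{1/2-\delta}$ be an integer. Put $h:=1/\lceil\sqrt m\rceil$. A graph is *admissible* if it has order $m$ edges and maximum degree $O(D)$, with fixed implied constants. Deleting the edges at boundedly many vertices preserves admissibility. Isolated vertices play no role.

All estimates are uniform over admissible graphs. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(m^{-A})$ for every $A$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le C_\varepsilon m^\varepsilon b$ for every $\varepsilon>0$.

## 3. Spacing of nearly maximal cliques

Let $H$ be admissible and $e=e(H)$. For intervals $I,J$ with disjoint interiors, let $\ell(I,J)$ be the largest size of a clique whose chords all join $I$ to $J$. Put $\bar\ell(I,J):=2\sqrt{2e|I||J|}$. The proof of the next lemma follows the small-box method of [18].

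**Lemma 3.1.** *Fix $0<\varepsilon<\delta/6$ and $\eta>0$. W.o.p., $|\ell(I,J)/\bar\ell(I,J)-1|\le\eta$ for all such $I,J$ with $|I|,|J|\ge m^\varepsilon h$ and $m^{-\varepsilon}\le|I|/|J|\le m^\varepsilon$.*

*Proof.* First take fixed $I,J$ with lengths in $[m^{\varepsilon/2}h,\,m^{2\varepsilon}h]$. Let $Y$ be the number of edges joining them, so that $\mathbb EY=2e|I||J|\to\infty$. The expected number of adjacent pairs of such edges is $O(mD(m^{2\varepsilon}h)^3)=o(1)$. Disjoint edges are independent, so $\operatorname{Var}Y\le\mathbb EY+o(1)$.

Condition on the sets of vertices with labels in $I$ and in $J$. When the $Y$ edges form a matching, they define a uniform permutation, and $\ell$ is the length of its longest increasing or decreasing subsequence. By the Logan–Shepp and Vershik–Kerov theorem [21], $\ell/\bar\ell\to1$ in probability.

Changing one label changes $\ell$ by at most one, and $\ell\ge n$ is certified by $2n$ labels. Talagrand's inequality [1, Section 7.7] therefore gives $\ell/\bar\ell=1+O(\eta)$ w.o.p. By a union bound this holds simultaneously for all such intervals with endpoints in $m^{-2}\mathbb Z$. W.o.p. no interval of length $m^{-2}$ contains more than $m^{\varepsilon/4}$ labels of nonisolated vertices, so the restriction on endpoints can be dropped.

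Now take $I,J$ as in the lemma. Divide each into $n$ equal parts, with $n$ chosen so that the shorter parts have length between $m^{3\varepsilon/4}h$ and $2m^{3\varepsilon/4}h$. Then $n\to\infty$. Number the parts of $I$ from left to right, and those of $J$ in the direction in which a clique traverses them. Concatenating cliques from the $n$ diagonal boxes gives the lower bound.

For the upper bound, fix a large integer $M$. Group the chords of a clique according to blocks of $M$ consecutive values of $i+j$, where $(i,j)$ is the box containing the chord. Each group lies in a rectangle of $a\times b$ boxes with $a+b\le M+1$. It therefore has at most $(1+O(\eta))(M+1)\bar\ell(I,J)/2n$ chords. There are at most $2n/M+1$ groups. Since $\eta$ and $M$ are arbitrary, the lemma follows. ∎

Fix a small $\varepsilon>0$, and put
$$
R:=\lceil m^\varepsilon\rceil,\qquad h_0:=R^{-4}h.
$$
Partition $[0,1]$ into intervals of length $h_0$. A *cell* is the set of chords joining two different intervals of the partition, called its *sides*. A cell is compatible with a clique, or within distance $r$ of a chord, if all of its chords are.

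Call a clique with endpoints $z_1<\dots<z_{2n}$ *even* if every interval of length $h$ contains at most $R$ endpoints, and consecutive terms of $0,z_1,\dots,z_{2n},1$ differ by at most $Rh$. The partner of $z_i$ is $z_{i+n}$, with indices modulo $2n$, in a crossing, and $z_{2n+1-i}$ in a nesting. Counting the endpoints between two points shows that any chords $\{s,t\},\{s',t'\}$ of an even clique satisfy
$$
\operatorname{dist}(s,s')\le Th\ \Longrightarrow\ \operatorname{dist}(t,t')\le 6TR^2h\qquad(T\ge1).\tag{3.1}
$$

**Proposition 3.1.** *Fix $K$ and a sufficiently small $\varepsilon$. W.o.p., each cell contains at most $R$ edges of $H$, and every $K$-clique $\mathcal C$ has the following properties.*

- *(a) $\mathcal C$ is even, and remains even when one compatible chord is added.*
- *(b) Every chord compatible with $\mathcal C$ is within distance $R^4h$ of a cell compatible with $\mathcal C$.*
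- *(c) Its endpoints satisfy $|z_i-i/2n|\le1/100$.*

We call the labelling *regular* when these conclusions hold.

*Proof.* A given cell contains $r$ disjoint edges with probability at most $(2eh_0^2)^r$. A given vertex has $r$ neighbours in a given side with probability $(O(Dh_0))^r$. Taking $r=\lceil R^{1/3}\rceil$ shows that w.o.p. every cell contains at most $2r^2\le R$ edges.

Apply Lemma 3.1 with $\varepsilon/10$ and a small $\eta$. Let $\mathcal C$ be a $K$-clique of size $n$, and let $c$ separate its left endpoints from its right endpoints. The box $[0,\frac12]\times[\frac12,1]$ shows that $n\ge(1-2\eta)\sqrt{2e}$. The expected number of cliques of size $n$ with all left endpoints in $[0,0.01]$ is at most $(2e/100)^n/n!^2$, which is exponentially small. Hence w.o.p. $c\ge0.01$, and similarly $c\le0.99$. Lemma 3.1 for $[0,c]\times[c,1]$ now gives $c=\frac12+O(\sqrt\eta)$ and $n=O(\sqrt m)$.

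Subdivide this box recursively. Given a box $I\times J$, split the chords of $\mathcal C$ in it into two consecutive halves, whose sizes differ by at most one. Split $I$ and $J$ between the halves. This gives two boxes whose relative side lengths are $(a,b)$ and $(1-a,1-b)$.

The chords of $\mathcal C$ in $I\times J$ can be replaced by any clique in the interior of that box. They therefore number at least $\ell(I,J)-K$. Apply Lemma 3.1 to the box and to its two children, first enlarging inside the parent any side of relative length less than $\eta$. We obtain
$$
ab\ge\tfrac14-O(\eta),\qquad(1-a)(1-b)\ge\tfrac14-O(\eta),
$$
which forces $a,b=\frac12+O(\sqrt\eta)$.

By induction, a box of depth $g$ has sides of length $2^{-g-1}(1+O(\sqrt\eta))^{g+1}$ and contains $2^{-g}n+O(1)$ chords of $\mathcal C$. Stop at the first $g$ with $2^{-g}\le R^{1/2}h$. If $\eta$ is small in terms of $\varepsilon$, all boxes have aspect ratio at most $R^{0.02}$, and the terminal boxes have sides in $[R^{0.48}h,R^{0.52}h]$. This justifies every use of Lemma 3.1.

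The sides of the terminal boxes partition $[0,1]$, and each contains order $R^{1/2}$ endpoints. This proves (a). The boxes of depth $10$ give (c), if $\eta$ is small enough.

For (b), we first show that every terminal box contains a cell compatible with $\mathcal C$. This is so if two consecutive chords in the box differ by more than $3h_0$ at both ends. Otherwise the box contains $r$ vertex-disjoint pairs of edges, with $r$ of order $R^{1/2}$, such that the two edges of each pair are within $3h_0$ at one end. In a fixed box of side $Rh$, the expected number of such configurations is at most
$$
\bigl((2e)^2(Rh)^3\cdot12h_0\bigr)^r=(O(1/R))^r .
$$
A union bound over boxes with corners in $h\mathbb Z^2$ rules this out w.o.p.

Finally, let $\{s,t\}$ be compatible with $\mathcal C$, and take a terminal box with $s$ in one of its sides. Apply (3.1) to $\{s,t\}$ and a chord of $\mathcal C$ in this box. It shows that $t$ is within $6R^3h$ of the other side. The compatible cell in this box proves (b). ∎

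## 4. The size of the active set

### 4.1. Planting

Let $\mathbf Q=(Q_1,\dots,Q_k)$ be a tuple of distinct cells. We use three notions.

- $\mathbf Q$ is *exclusive* if no even clique has chords in two of the cells. This does not depend on the graph or its labels.
- $\mathbf Q$ is *$K$-available* if each $Q_i$ is compatible with some $K$-clique.
- $\mathbf Q$ is a *$K$-cut* if every $K$-clique has a chord in some $Q_i$, and every $Q_i$ contains a chord of some $K$-clique.

Cuts are easy to count, because each one constrains all the others. The next lemma transfers such counts to available tuples.

**Lemma 4.1.** *Given $k$ and $K$, there are integers $K'\ge K$ and $j$, depending only on $k,K,\delta$, with the following property. For every sufficiently small $\varepsilon$ and every family $\mathcal F$ of exclusive $k$-tuples,*
$$
\mathbb E\,\#\{K\text{-available }\mathbf Q\in\mathcal F\}\le C R^{9jk}\,\mathbb E\bigl[\#\{K'\text{-cuts in }\mathcal F\};\ \text{regular}\bigr]+C .
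$$
*Here regularity refers to $K'$-cliques.*

*Proof.* Set
$$
r=\lceil8k/\delta\rceil,\qquad g=2kr,\qquad K'=K+g,\qquad j=2K+2g+1.
$$
Fix $\mathbf Q\in\mathcal F$, and let $\Pi$ be the random labelling of $H$.

Independently of $\Pi$, choose uniformly a sequence of $jk$ oriented edges forming an induced matching, and let $W$ be its vertex set. Each edge excludes $O(D^2)=o(m)$ others, so there are $(1-o(1))(2e)^{jk}$ such sequences. Split the sequence into $k$ groups of $j$ edges. Resample the labels of $W$, conditioned on the event that for each $i$ the $i$th group forms a clique in $Q_i$, oriented from left to right. Call the result $\Pi'$, and call these edges *planted*.

The conditioning event has probability $(h_0^{2j}/j!)^k$. Average over the sequence, and recall that in a regular labelling each cell contains at most $R$ edges. For any event $\mathcal E$ and any $A$, we get
$$
\mathbb P\{\Pi'\in\mathcal E\}\le CR^{9jk}\,\mathbb P\{\Pi\in\mathcal E,\ \Pi\text{ regular}\}+O(m^{-A}).\tag{4.1}
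$$
In particular, $\Pi'$ is regular w.o.p.

Let $\mathcal B$ be the event that some interval of length $R^3h$ (an arc, if $X=\mathrm{cr}$) contains the labels of $r$ neighbours of $W$ lying outside $W$. There are $O(D)$ such neighbours. For $\varepsilon\le\delta/6$,
$$
\mathbb P(\mathcal B)\le Ch^{-1}(DR^3h)^r=O(m^{-3k}).
$$

Suppose that $\mathcal B$ fails and $\Pi'$ is regular. A $K'$-clique of $\Pi'$ consists of three kinds of edges.

- At most $X(\Pi)$ of its edges avoid $W$.
- At most $j$ are planted, since $\mathbf Q$ is exclusive.
- The others join $W$ to its complement. Among these, consider the edges whose $W$-endpoint lies in a given side of a given $Q_i$. By (3.1), their other endpoints lie in an interval of length $R^3h$, so there are fewer than $r$ of them. Hence there are at most $g$ edges of this kind.

Thus $X(\Pi')\le X(\Pi)+j+g$, and a $K'$-clique of $\Pi'$ with no planted edge has at most $X(\Pi)+g$ chords.

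Suppose also that $\Pi$ is regular and that $\mathbf Q$ is $K$-available for $\Pi$, through cliques $\mathcal C_1,\dots,\mathcal C_k$ chosen as functions of $\Pi$. These have $O(R/h)$ vertices. Given $\Pi$, the set $W$ avoids all of them with probability $1-O(RDh)\ge\frac12$.

When it does, $\mathcal C_i$ and the $i$th planted group form a clique of $\Pi'$ of size at least $X(\Pi)-K+j$. This is a $K'$-clique of $\Pi'$. Moreover, every $K'$-clique of $\Pi'$ has at least
$$
X(\Pi)-K+j-K'=X(\Pi)+g+1
$$
chords, so it contains a planted edge. Hence $\mathbf Q$ is a $K'$-cut for $\Pi'$. We conclude that
$$
\mathbb P\{\mathbf Q\text{ is $K$-available for }\Pi\}\le2\,\mathbb P\{\mathbf Q\text{ is a $K'$-cut for }\Pi'\}+O(m^{-3k}).
$$
Apply (4.1) and sum over $\mathcal F$, which has at most $h_0^{-2k}\le m^{2k}$ members. ∎

It is essential that $j$ does not depend on $\varepsilon$. The loss $R^{9jk}$ can therefore be made an arbitrarily small power of $m$.

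### 4.2. Sections

**Proposition 4.1.** *Fix $K$ and $\varepsilon_1>0$. W.o.p., for every interval $I$ of length $h$, the set*
$$
\{t:\ \{s,t\}\text{ is $K$-active for some }s\in I\}
$$
*can be covered by $m^{\varepsilon_1}$ intervals of length $h$.*

*Proof.* By a union bound it suffices to treat a fixed $I$. Let $Y$ be the largest number of points of the displayed set that are pairwise more than $R^7h$ apart. The set can be covered by $O(YR^7)$ intervals of length $h$.

Let $\mathcal F$ consist of the exclusive $k$-tuples in which every cell has a side within $R^4h$ of $I$. In a regular labelling, Proposition 3.1(b) attaches a cell to each of the $Y$ points. These cells are distinct, and any $k$ of them form an exclusive tuple by (3.1). So $\mathcal F$ has at least $Y(Y-1)\cdots(Y-k+1)$ $K$-available members.

Now let $\mathbf Q,\mathbf Q'\in\mathcal F$ be two $K'$-cuts. Each $Q_i'$ contains a chord of a $K'$-clique, and that clique also has a chord in some $Q_l$. By (3.1), $Q_i'$ lies within $O(R^6h)$ of $Q_l$. Only $O(R^{20})$ cells do so, and therefore $\mathcal F$ contains $O(R^{20k})$ cuts.

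Lemma 4.1 and Markov's inequality give, for every $A$,
$$
\mathbb P\{Y>m^{\varepsilon_1/2}\}\le CR^{(9j+20)k}m^{-k\varepsilon_1/2}+O(m^{-A}).
$$
Choose $k$ large, which determines $j$, and then choose $\varepsilon$ small. ∎

### 4.3. Three chords

**Proposition 4.2.** *Let $J$ be a simple graph with at most three edges, whose vertices may or may not belong to $H$. For every fixed $K$,*
$$
\mathbb P\{\text{every edge of $J$ is $K$-active for }H\}\prec h^{e(J)}.
$$

*Proof.* Delete the edges of $H$ that meet $J$. By Lemma 2.1(2), after increasing $K$ we may assume that the labels of $J$ are independent of $H$.

If $J$ is a forest, integrate out its leaves one at a time, using Proposition 4.1. It remains to treat a triangle, with labels $x<y<z$. We work on the regular event. Below, the exponent in $R^{O(1)}$ does not depend on $\varepsilon$.

If $X=\mathrm{cr}$, Proposition 3.1(c) shows that the endpoints of an active chord are more than $1/3$ apart on the circle. No triangle has this property. So let $X=\mathrm{ne}$.

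*Triangles with a short side.* Suppose that $\min(y-x,z-y)\le R^7h$. An active chord of length at most $R^7h$ is within $R^4h$ of an available cell whose chords have length at most $2R^7h$. Apply Lemma 4.1 with $k=1$ to the family of these short cells.

Fix a nesting of maximal size and a point inside its innermost chord. Every cut contains a chord of this nesting, so every short cut lies within $O(R^7h)$ of that point. There are $R^{O(1)}$ such cells. Thus the expected area of the short active chords is at most $R^{O(1)}h^2$. The third label contributes a further factor $O_\prec(h)$ by Proposition 4.1.

*Other triangles.* Suppose that $y-x$ and $z-y$ exceed $R^7h$, and put $\rho=R^4h$. Let $\mathcal F$ be the family of triples of cells lying within $\rho$ of $\{x,y\}$, $\{y,z\}$ and $\{x,z\}$ respectively, for some such $(x,y,z)$. For each member of $\mathcal F$ fix one such $(x,y,z)$, called its coordinates.

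By (3.1), these triples are exclusive. Each accounts for a set of triangles of volume $O(\rho^3)$. By Proposition 3.1(b) and Lemma 4.1, it suffices to show that w.o.p. $\mathcal F$ contains $R^{O(1)}$ $K'$-cuts.

Call two cuts *distant* if $|x-x'|$, $|y-y'|$ and $|z-z'|$ all exceed $2\rho$. We claim that no three cuts are pairwise distant.

First take two distant cuts with $y<y'$. Suppose that $x<x'$. Some $K'$-clique has a chord near $\{x,y\}$. Every chord in the cells of the second cut has both a larger left endpoint and a larger right endpoint, so it is not nested with this chord. The clique therefore misses the second cut, which is impossible. Hence $x>x'$. The mirror argument, starting from a chord near $\{y',z'\}$, gives $z>z'$.

Three pairwise distant cuts would thus satisfy
$$
y_1<y_2<y_3,\qquad x_1>x_2>x_3,\qquad z_1>z_2>z_3 .
$$
Take a $K'$-clique with a chord near $\{x_2,z_2\}$. Chords near $\{y_1,z_1\}$ or $\{x_1,z_1\}$ are not nested with it, so the clique has a chord near $\{x_1,y_1\}$. Chords near $\{x_3,y_3\}$ or $\{x_3,z_3\}$ are not nested with it either, so the clique has a chord near $\{y_3,z_3\}$. These last two chords span disjoint intervals, since $y_3-y_1>2\rho$. This contradiction proves the claim.

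Take a maximal family of pairwise distant cuts; it has at most two members. Every cut has a coordinate within $2\rho$ of the corresponding coordinate of one of them. The cells of a cut contain $(K'+1)$-active chords. Hence Proposition 4.1 confines its other two coordinates to $R^{O(1)}$ intervals of length $h$. This leaves $R^{O(1)}$ cuts, as required. ∎

## 5. Proof of Proposition 1.1

Write $\varphi(H)=f(X(H))$ and $\nabla_a\varphi(H)=\varphi(H+a)-\varphi(H)$, where $a$ is a pair of vertices. New vertices receive independent labels.

**Lemma 5.1.** *Let $H'\subset H$ be admissible, and suppose that a bounded set of vertices meets every edge of $T=E(H)\setminus E(H')$. For distinct pairs $a,b\notin E(H)$,*
$$
\mathbb E|\nabla_a\varphi(H)|\prec h,\qquad\mathbb E|\nabla_a\nabla_b\varphi(H)|\prec h^2,\tag{5.1}
$$
$$
\mathbb E\bigl|\nabla_a\nabla_b\varphi(H)-\nabla_a\nabla_b\varphi(H')\bigr|\prec|T|h^3,\tag{5.2}
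$$
$$
\mathbb E\Bigl|\nabla_a\varphi(H)-\nabla_a\varphi(H')-\sum_{c\in T}\nabla_a\nabla_c\varphi(H')\Bigr|\prec|T|^2h^3.\tag{5.3}
$$

*Proof.* Let $r$ be the size of a bounded vertex set meeting all of $T\cup\{a,b\}$. Say that an edge is active if it is $r$-active for $H'$. By Lemma 2.1(3), for any $S\subset T\cup\{a,b\}$ the value $\varphi(H'+S)$ is unchanged when the inactive edges of $S$ are removed.

The variables in (5.1) are bounded, and vanish unless $a$, respectively both $a$ and $b$, are active. The variable in (5.2) is bounded, and vanishes unless $a$, $b$ and some edge of $T$ are active.

Let $\nu$ be the number of active edges in $T$. The variable in (5.3) vanishes unless $a$ is active and $\nu\ge2$. In that case it is at most $2+2\nu\le6\binom\nu2$. Proposition 4.2 now gives all the bounds. ∎

The quantity $B(H)$ is the expected second difference along a new two-edge path, minus the expected second difference along two new disjoint edges. So, with $H'$ and $T$ as in the lemma,
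$$
B(H)\prec h^2,\qquad B(H)-B(H')\prec|T|h^3.\tag{5.4}
$$

Now let $a=uv$, and let $a'$ be an edge on two new vertices. Let $T$ be the set of the $d_u+d_v$ edges of $H$ at $u$ or $v$, and put $H_0=H-T$. Since $u$ and $v$ are isolated in $H_0$, we have $\mathbb E\nabla_a\varphi(H_0)=\mathbb E\nabla_{a'}\varphi(H_0)$. Apply (5.3) to $a$ and to $a'$ and subtract:
$$
\Phi(H+a)-\Phi(H+a')=\sum_{c\in T}\mathbb E\bigl[\nabla_a\nabla_c\varphi(H_0)-\nabla_{a'}\nabla_c\varphi(H_0)\bigr]+O_\prec(D^2h^3).
$$

For $c\in T$, let $H_c$ be obtained from $H_0$ by deleting all edges at the endpoint of $c$ outside $\{u,v\}$. By (5.2), replacing $H_0$ by $H_c$ changes the summand by $O_\prec(Dh^3)$. The vertices of $a$, $a'$ and $c$ are isolated in $H_c$. The edges $a,c$ form a two-edge path, while $a',c$ are disjoint. So the new summand is exactly $B(H_c)$.

By (5.4), $B(H_c)=B(H)+O_\prec(Dh^3)$. Summing over $T$ gives
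$$
\Phi(H+uv)-\Phi(H\sqcup M_1)=(d_u+d_v)B(H)+O_\prec(D^2h^3)\tag{5.5}
$$
for every admissible $H$. This proves Proposition 1.1. ∎

## 6. Proof of Theorem 1.3

We turn $G$ into a star forest while keeping $w$ nearly constant. Let $e=e(G)$, and remove the edges of $G$ one at a time. After each removal, add one edge on a separate set of vertices. This gives graphs $G_0=G,G_1,\dots,G_e$, each with $e$ edges.

The new edges are arranged in batches of $4D$. If the current value of $w$ is less than $w(G)$ at the start of a batch, the batch forms a star. Otherwise it consists of isolated edges. A final incomplete batch also consists of isolated edges.

The removals in one batch lower $w$ by at most $8D(D-1)$, which is less than the amount $\binom{4D}2$ that a star adds. By induction, $\omega_i:=w(G_i)-w(G)$ satisfies $|\omega_i|\le\binom{4D}2$ at the end of each full batch. Hence $\omega_i=O(D^2)$ for all $i$.

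Let $H_i$ be $G_{i-1}$ with its $i$th removal carried out, so that $G_{i-1}$ and $G_i$ are each $H_i$ plus one edge. Adding an edge $uv$ raises $w$ by $d_u+d_v$. Two applications of (5.5) therefore give
$$
\Phi(G_i)-\Phi(G_{i-1})=(\omega_i-\omega_{i-1})B(H_i)+O_\prec(D^2h^3).
$$
By (5.4), $B(H_i)\prec h^2$ and $B(H_i)-B(H_{i+1})\prec h^3$. Summation by parts yields
$$
\Phi(G_e)-\Phi(G)\prec D^2h^2+mD^2h^3=O(D^2h).
$$

The graph $S=G_e$ is a disjoint union of isolated edges and stars with $4D$ edges, and $w(S)=w(G)+O(D^2)$. Construct $S'$ from $G'$ in the same way. The numbers of stars in $S$ and $S'$ differ by $O(1+|w(G)-w(G')|/D^2)$.

By (5.4) and (5.5), breaking one star into isolated edges changes $\Phi$ by $O_\prec(D^2h^2)$. Once the numbers of stars agree, the two forests differ by $|e(G)-e(G')|$ isolated edges. Each of these changes $\Phi$ by $O_\prec(h)$, by (5.1). Altogether,
$$
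\Phi(G)-\Phi(G')\prec|e(G)-e(G')|\,h+|w(G)-w(G')|\,h^2+D^2h.\qquad∎
$$

## 7. Proof of Theorem 1.2

We use the standard interpolation formula for a covariance; see, for example, [8]. Let $U$ be the labelling. Obtain $U^t$ from it by resampling each label independently with probability $t$; the other labels are *kept*. Put
$$
\Theta(t)=\mathbb E\bigl[f(\mathrm{cr}(U))\,g(\mathrm{ne}(U^t))\bigr].
$$
The covariance is $\Theta(0)-\Theta(1)$.

Let $\alpha_v$ and $\beta_v$ be the amounts by which $f(\mathrm{cr}(U))$ and $g(\mathrm{ne}(U^t))$ decrease when $v$ is deleted. Both are at most $1$ in absolute value. The values after the deletion do not depend on the labels of $v$, so
$$
-\Theta'(t)=\sum_v\bigl(\mathbb E[\alpha_v\beta_v\mid v\text{ kept}]-\mathbb E[\alpha_v\beta_v\mid v\text{ resampled}]\bigr).
$$

Choose a crossing $\mathcal C$ of maximal size for $U$, and a nesting $\mathcal C'$ of maximal size for $U^t$. If $\alpha_v\beta_v\ne0$, there are edges $vu\in\mathcal C$ and $vu'\in\mathcal C'$. By Lemma 2.1(3), they are $3$-active for $G-\{v,u,u'\}$, for the respective statistics and labellings. Fix $u,u'$ and condition on which vertices are kept.

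If $v$ is resampled, its two labels are independent. If $v$ is kept, but $u\ne u'$ or $u=u'$ is resampled, then the label of $u$ in $U$ and the label of $u'$ in $U^t$ are independent. In both cases, Proposition 4.1 requires two independent labels each to lie in a set of measure $O_\prec(h)$. The total contribution of these cases is
$$
O_\prec\Bigl(h^2\sum_vd_v^2\Bigr)=O_\prec\Bigl(1+\frac{w(G)}m\Bigr).
$$

In the remaining case, $v$ is an endpoint of an edge of $\mathcal C\cap\mathcal C'$ whose two labels are kept. There is at most one such edge, because two chords cannot be both crossing and nested. After conditioning on $v$ being kept and summing over $v$, this case contributes at most $2/(1-t)$. It also contributes at most $2m(1-t)$, since the other endpoint must be kept. The minimum of these two bounds has integral $O(\log m)$ over $[0,1]$. ∎

## 8. Proof of Theorem 1.1 and Corollary 1.2

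Let $\Gamma$ be the Erdős–Rényi graph on $N$ vertices with edge probability $p=q^2$. The following result is proved in Section 9.

**Proposition 8.1.** *If $q\to0$ and $Nq\to\infty$, then for both $X=\mathrm{cr}$ and $X=\mathrm{ne}$,*
$$
\frac{X(\Gamma)-Nq/(1+q)}{2^{-1}(Nq)^{1/3}}
$$
*converges in distribution to $F$.*

Given $m$ and $d$ with $m^{1/12}\le d=o(\sqrt m)$, take $N=\lceil2m/d\rceil$ and $p=m/\binom N2$. Then
$$
Nq=\sqrt{2m}+O(1),\qquad Nq^2=d+O(1),\qquad Nq^3\sim\frac{d^2}{\sqrt{2m}}.
$$
Consequently
$$
\frac{Nq}{1+q}=\sqrt{2m}-d+(1+o(1))\frac{d^2}{\sqrt{2m}}+O(1),\qquad 2^{-1}(Nq)^{1/3}\sim\sigma_m.\tag{8.1}
$$
Moreover $\mathbb Ew(\Gamma)=m(N-2)p=md+O(d^2)$ and $\operatorname{Var}w(\Gamma)=O(md^2)$. The inequalities of Chebyshev and Chernoff give
$$
e(\Gamma)=m+O_{\mathbb P}(\sqrt m),\qquad w(\Gamma)=md+O_{\mathbb P}(d\sqrt m),\qquad\mathbb P\{\Delta(\Gamma)\le2d\}\to1.\tag{8.2}
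$$

Let $G$ have $m$ edges and $\Delta=\Delta(G)\le m^{1/2-\delta}$. Choose $d=w(G)/m+m^{1/12}$, which is at most $\Delta+m^{1/12}$. Condition on $\Gamma$, order its vertices at random, and apply Theorem 1.3 with a smaller $\delta$. With probability tending to one, the Wasserstein distance between the law of $X(G)$ and the conditional law of $X(\Gamma)$ is
$$
O_\prec\bigl(m^{1/12}+\Delta^2/\sqrt m\bigr).
$$
Together with Proposition 8.1 and (8.1), this proves Corollary 1.2.

If $\Delta\le m^{1/3-\delta}$, this distance is $o(\sigma_m)$, and (8.1) reads $Nq/(1+q)=\mu(G)+o(\sigma_m)$. So both normalized statistics converge to $F$.

Now apply Theorem 1.2 to bounded Lipschitz functions of the normalized statistics. Their covariance is $O_\prec(\Delta/\sigma_m^2)$, which tends to zero. Hence the two limits are independent.

For the last assertion of Theorem 1.1, take $d=am^{1/3}$ with $0<a<c/3$. By (8.2), $\mu(\Gamma)=\sqrt{2m}-d+O_{\mathbb P}(1)$. By (8.1) and Proposition 8.1, the distribution function of $(X(\Gamma)-\mu(\Gamma))/\sigma_{e(\Gamma)}$ converges to $F(x-2^{1/3}a^2)$.

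Suppose that the theorem held for every sequence with $\Delta\le c\,e(G)^{1/3}$. The convergence would then be uniform over such graphs. Averaging over $\Gamma$ would give the limit $F(x)$, a contradiction. ∎

## 9. A model problem: the Erdős–Rényi graph

We prove Proposition 8.1 from known identities. The law of $\Gamma$ is invariant under relabelling, so we may use the natural order on $[N]$.

Among simple graphs on $[N]$ with a given number of edges, as many have no $k$-crossing as have no $k$-nesting. This follows from a theorem of Jonsson and Welker [16]; see [11, Section 2]. Hence $\mathrm{cr}(\Gamma)$ and $\mathrm{ne}(\Gamma)$ have the same law, and we treat the latter.

Give each pair of vertices an independent multiplicity, equal to $a\ge0$ with probability $(1-p)p^a$. The pairs of positive multiplicity form $\Gamma$. The Robinson–Schensted–Knuth correspondence maps the symmetric matrix of multiplicities to a semistandard tableau with even columns and $2\,\mathrm{ne}(\Gamma)$ rows. The resulting Schur function sum is an average over $Sp(2k)$, and so a Toeplitz minus Hankel determinant [4]:
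$$
\begin{aligned}
\mathbb P\{\mathrm{ne}(\Gamma)\le k\}&=(1-p)^{\binom N2}\sum_{\lambda'\text{ even},\ \lambda_1'\le2k}s_\lambda(q,\dots,q)\\
&=(1-p)^{\binom N2}\det[\psi_{a-b}-\psi_{a+b}]_{a,b=1}^k .
\end{aligned}
$$
Here $s_\lambda$ has $N$ arguments, and $\psi_n$ are the Fourier coefficients of $\psi(z)=(1-qz)^{-N}(1-q/z)^{-N}$.

We apply the identity of Basor and Ehrhardt [6, Proposition 4.1, case III] with $\psi_+(z)=(1-qz)^{-N}$. It says that the determinant equals
$$
(1-p)^{-\binom N2}\det\bigl(I-[b_{i+j+2}]_{i,j\ge k}\bigr),
$$
where $b_n$ are the Fourier coefficients of $\psi_+(1/z)/\psi_+(z)$. Conjugating by the signs $(-1)^i$, we obtain
$$
\mathbb P\{\mathrm{ne}(\Gamma)\le k\}=\det\bigl(I-[c_{i+j+2}]_{i,j\ge k}\bigr),\qquad\sum_nc_nz^n=\Bigl(\frac{1+qz}{1+q/z}\Bigr)^N.\tag{9.1}
$$

Put $n_0=2Nq/(1+q)$ and $\kappa^3=Nq(1-q)/(1+q)^3$, so that $\kappa\sim(Nq)^{1/3}\to\infty$. At $z=e^\zeta$, the logarithm of the generating function in (9.1) is
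$$
S(\zeta)=2N\sum_{l\ge1}(-1)^{l-1}\frac{q^l}{l}\sinh(l\zeta).
$$
Taylor expansion gives $S(\zeta/\kappa)=n_0\zeta/\kappa+\zeta^3/3+o(1)$, locally uniformly in $\zeta$.

Since $1-\cos l\theta\le l^2(1-\cos\theta)$ and $q\to0$, the term $l=1$ dominates the variation of $\operatorname{Re}S$ along the line $\operatorname{Re}\zeta=1/\kappa$. It follows that
$$
\operatorname{Re}S\bigl((1+iy)/\kappa\bigr)\le n_0/\kappa+C-cy^2\qquad(|y|\le\pi\kappa).
$$
Write $n=n_0+\kappa x$, and use Cauchy's formula on the circle $|z|=e^{1/\kappa}$. We get $|\kappa c_n|\le Ce^{-x}$. By dominated convergence, locally uniformly in $x$,
$$
\kappa c_n\longrightarrow\frac1{2\pi i}\int_{1+i\mathbb R}e^{\zeta^3/3-x\zeta}\,d\zeta=\operatorname{Ai}(x).
$$

Take $k=\lfloor(n_0+\kappa s)/2\rfloor$. By Hadamard's inequality and the exponential bound, we may pass to the limit term by term in the Fredholm expansion of (9.1). The limit is the determinant on $L^2(0,\infty)$ of the identity minus the kernel $\operatorname{Ai}(x+y+s)$. Ferrari and Spohn [13] proved that this determinant equals $F(s)$. ∎

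The law of large numbers with constant $q/(1+q)$ is the one known for increasing sequences of Bernoulli points on the lattice [10]. For Tracy–Widom limits in the closely related geometric model on a rectangle, see [14].
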